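# Eyring–Kramers asymptotics for chaotic random Poincaré maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Markov chains obtained by adding weak noise to a diffeomorphism with hyperbolic recurrent dynamics. Examples include stroboscopic Poincaré maps of periodically forced stochastic differential equations. Attractors may be strange, and basin boundaries may be fractal. Under a transversality condition on optimal paths, we determine the metastable eigenvalue and the mean transition time up to a factor $1+o(1)$. In any dimension, the transition rate is given by the Laplace transform of a noise-independent measure, built from the Sinai–Ruelle–Bowen measure and Van Vleck determinants. In dimension two, when the optimal path is unique, this yields an explicit Eyring–Kramers law. Its prefactor oscillates log-periodically, and its exponent depends on the multipliers of one periodic orbit. In dimension three no such law holds in general: we construct a smooth family in which, for a residual set of parameters, the prefactor has no exponent.

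*2020 Mathematics Subject Classification.* 60J05, 37D20 (primary), 60F10, 34F05 (secondary).

## 1 Introduction

A periodically forced differential equation is conveniently studied through its time-one map, or stroboscopic Poincaré map. Noise of small intensity $\sigma$ turns this map into a continuous-space Markov chain, a *random Poincaré map*. If there are several attractors, the chain is metastable: it stays near one of them for a very long time $\tau$ before moving to another.

The theory of Freidlin and Wentzell [11], extended to discrete time by Kifer [16], shows that $\sigma^2\log\mathbb E[\tau]$ converges to a barrier height $H$. An *Eyring–Kramers law* also identifies the prefactor of $e^{H/\sigma^2}$. Such laws have been proved for reversible diffusions [8], for non-reversible diffusions with a Gibbs invariant measure or a similar structure [18, 19, 20, 21], and for slow periodic forcing [4]. A formula for general transitions between equilibria was derived formally in [7]. Periodic orbits bring in functions that are periodic in $\log\sigma$ [6, 22]. Prefactors for one-dimensional maps have been computed in the physics literature [10, 24].

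Baudel and Berglund [3] developed the spectral theory of random Poincaré maps whose attractors are periodic orbits; see also [5]. They expressed the metastable eigenvalues and transition times through committor functions. They pointed out that sharp asymptotics for general non-reversible systems were missing.

General non-reversible systems, however, are not limited to equilibria and periodic orbits. Already forced oscillators display strange attractors and fractal basin boundaries. Quasipotentials of such systems were studied in [12]. Numerical work indicates that escape paths are organised by periodic orbits [17, 26], and scaling laws near a crisis were derived heuristically in [13, 27]. To our knowledge, no sharp asymptotics has been proved for the escape from a strange attractor of a diffeomorphism. The usual approach starts from one smooth WKB state. Here there are uncountably many locally optimal paths, with actions accumulating at $H$, and none of them dominates.

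The aim of the present work is to solve this problem for uniformly hyperbolic dynamics. We obtain three main results.

- Theorem 3.3 gives the transition rate up to a factor $1+O(\sigma^{2/5})$, in any dimension. It also shows that the quasistationary density is a superposition of WKB states, weighted by the Sinai–Ruelle–Bowen (SRB) measure. Optimal paths need not be unique, and may visit several chaotic saddles.
- Theorem 3.4 evaluates this formula in dimension two. A unique optimal path must connect two periodic orbits, and the prefactor of the rate is $\sigma^{2+2\alpha}$ times two explicit log-periodic functions. Here $\alpha$ is a ratio of Lyapunov exponents.
- Theorem 3.5 shows that power laws fail in dimension three. In a smooth one-parameter family, the prefactor reads off the binary digits of the parameter.

The proofs apply Laplace's method to paths whose length is a power of $\log(1/\sigma)$. Expansions of this kind were used formally for noisy repellers in [28]. The uniform convexity that justifies them is the "phonon gap" of Aubry, MacKay and Baesens [1]. Sums over paths are controlled by the thermodynamic formalism of Bowen and Ruelle [9, 25]. As in [3], we work with quasistationary distributions and a positivity condition for iterated kernels.

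Section 2 describes the set-up, Section 3 states the results, and Section 4 outlines the proof. Sections 5, 6 and 7 treat the second variation, a priori estimates, and the measure on paths. Section 8 completes the proofs. Appendix A verifies our assumption on the kernel for diffusions.

*Notations:* We write $\varepsilon=\sigma^2$ and $L=\log(1/\varepsilon)$. The constants $C,c>0$ and $\theta\in(0,1)$ are independent of $\varepsilon$ and may change from line to line. The relation $X\asymp Y$ means $cY\le X\le CY$. A quantity is $O(\varepsilon^\infty)$ if it is $O(\varepsilon^k)$ for every $k$. Balls are denoted $\mathbb B(x,r)$.

## 2 Set-up

### 2.1 Deterministic system

Let $M$ be a flat torus of dimension $d$ and arbitrary size, and let $f$ be a $C^\infty$ diffeomorphism of $M$. We fix a nonempty compact set $B$ with $f(B)\subset\operatorname{int}B$. One should think of $B$ as a neighbourhood of all attractors but one. We write $D=M\setminus B$, and $\mathcal B=\bigcup_{n\ge0}f^{-n}(B)$ for the basin of $B$, which is open.

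**Assumption 2.1 (Hyperbolic limit sets).** The part of the chain recurrent set of $f$ that lies in $D$ is hyperbolic. It is thus a finite union of basic sets. Exactly one of them, $\Lambda$, is an attractor, and $\Lambda$ is topologically mixing.

We call the other basic sets in $D$ *saddles*. Let $u$ and $s$ be the unstable and stable dimensions of $\Lambda$, let $\mu$ be its SRB measure, and let $m^u$ be the volume on unstable manifolds. On any basic set we put
$$\operatorname{Jac}_n(y)=\bigl|\det Df^n(y)|_{E^u}\bigr|,\qquad \Delta(y,y')=\lim_{n\to\infty}\frac{\operatorname{Jac}_n(f^{-n}y)}{\operatorname{Jac}_n(f^{-n}y')}\quad\text{for }y'\in W^u(y).$$

### 2.2 Stochastic system

Let $(X_n)$ be a Markov chain on $M$, whose kernel $K$ has a continuous positive density $k=k_\varepsilon$.

**Assumption 2.2 (Weak noise).** There are a Lipschitz function $J\ge0$ on $M\times M$, vanishing exactly on the graph of $f$, and an open set $\mathcal R$ containing this graph, such that the following holds.

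(a) $k\le\varepsilon^{-C}e^{-J/\varepsilon}$ on $M\times M$.

(b) On $\mathcal R$, $J$ is smooth, and locally uniformly
$$k=(2\pi\varepsilon)^{-d/2}\,a\,e^{-J/\varepsilon}\,[1+O(\varepsilon)]$$
for a smooth function $a>0$.

(c) On $\mathcal R$, the matrix $\partial_1\partial_2J$ is invertible, and each of $\partial_1J$, $\partial_2J$ vanishes only on the graph of $f$.

(d) If $y$ minimises $J(x,\cdot)+J(\cdot,z)$, then $(x,y)$ and $(y,z)$ belong to $\mathcal R$.

**Proposition 2.3.** *Assumption 2.2 holds in the following two cases.*

1. *$X_{n+1}=f(X_n)+\sigma\xi_{n+1}$, with independent standard Gaussian vectors $\xi_n$.*
2. *$X_n=Z_n$, where $dZ_t=b(t,Z_t)\,dt+\sigma g(t,Z_t)\,dW_t$ is an elliptic SDE on $M$ with smooth coefficients of period $1$ in $t$. Here $f$ is the time-one map of $b$, and $J$ is the least Freidlin–Wentzell action over one period.*

The proof is given in Appendix A. Assumption 2.2 implies that $J(x,y)\asymp\operatorname{dist}(y,f(x))^2$. On the graph of $f$, the matrix $G=\partial_2^2J$ is positive definite, and
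$$D^2J[(v,v'),(v,v')]=\langle v'-Df\,v,\;G(v'-Df\,v)\rangle,\qquad a=\sqrt{\det G}.\tag{2.1}$$
The last identity holds because $K$ has total mass $1$.

### 2.3 Optimal paths

A *path* is a finite or infinite sequence $\gamma=(\gamma_j)$ in $M$. Its *steps* are the pairs $(\gamma_j,\gamma_{j+1})$, and its *action* is $I(\gamma)=\sum_jJ(\gamma_j,\gamma_{j+1})$. A path with steps in $\mathcal R$ is an *extremal* if $\partial I/\partial\gamma_j=0$ at all interior times.

We write $\mathcal H$ for the Hessian of $I$, a block-tridiagonal matrix. Unless stated otherwise, it acts on variations vanishing at both ends. A *Jacobi field* is a sequence $v$ with $(\mathcal Hv)_j=0$ at all interior times.

Let $V(x)$ be the infimum of the action over paths from $\Lambda$ to $x$, and $U(x)$ the infimum over paths from $x$ to $B$. Both functions are Lipschitz and constant on basic sets, and $V>0$ off $\Lambda$. The barrier height is $H=\min_BV$. We call a step $(x,y)$ *optimal* if
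$$V(x)+J(x,y)+U(y)=H,$$
and a path optimal if all its steps are. Optimal paths minimise the action between their endpoints. By dynamic programming, they extend to bi-infinite optimal paths. Hence the optimal steps form a compact subset of $\mathcal R$.

**Assumption 2.4 (Nondegeneracy).** No bi-infinite optimal path in $D$ carries a nonzero bounded Jacobi field.

This is automatic for orbits in a basic set. For a path connecting two basic sets, it is the usual transversality of the stable and unstable manifolds of the symplectic map generated by $J$.

### 2.4 Process killed upon hitting $B$

Let $\tau=\inf\{n\ge0:X_n\in B\}$. Let $K_D$ be the kernel of the chain killed at time $\tau$, and $k_D^n$ the density of $K_D^n$. By Jentzsch's theorem, $K_D$ has a principal eigenvalue $\lambda_0\in(0,1)$ and a quasistationary density $\pi_0$, with $\pi_0K_D=\lambda_0\pi_0$. Under $\mathbb P_{\pi_0}$, the time $\tau$ is geometric with mean $1/(1-\lambda_0)$.

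To measure the flux into $B$, fix a smooth $\chi:M\to[0,1]$, equal to $1$ near $B$ and supported in $f^{-1}(\operatorname{int}B)$. Put
$$\psi=\chi\circ f-\chi\ge0,\qquad D_0=\overline{\{\chi<1\}}\subset D.$$
The sum of $\psi$ along a full orbit of $f$ that enters $B$ from outside equals $1$.

### 2.5 Extremals and their weights

Fix a small $\eta>0$. A path from $\Lambda$ to $x\in D_0$ is *near-optimal* if $I+U(x)\le H+\eta$. Let $\mathcal E_x$ be the set of near-optimal extremals $(\gamma_j)_{j\le0}$ with $\gamma_0=x$ and $\operatorname{dist}(\gamma_j,\Lambda)\to0$ as $j\to-\infty$.

For such a $\gamma$, let $W(\gamma)$ be the set of $y\in\Lambda$ with $|\gamma_j-f^jy|\to0$. For $y\in W(\gamma)$, define the Van Vleck weight
$$A(y,\gamma)=\lim_{n\to\infty}A_n(y,\gamma),\qquad A_n(y,\gamma)=\frac{\operatorname{Jac}_n(f^{-n}y)\prod_{j=-n}^{-1}a(\gamma_j,\gamma_{j+1})}{\sqrt{\det\mathcal H_n}}.\tag{2.2}$$
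Here $\mathcal H_n$ is the Hessian of $I(\gamma_{-n},\dots,\gamma_0)$ on variations with $v_{-n}\in E^u(f^{-n}y)$ and $v_0=0$.

**Proposition 2.5.** *Let Assumptions 2.1, 2.2 and 2.4 hold, and let $\eta$ be small. Each $W(\gamma)$ is an unstable manifold of $\Lambda$, and the limit (2.2) exists and is positive. There is a unique measure $\mathfrak m_x$ on $\mathcal E_x$ such that, for all measurable $F\ge0$,*
$$\int\mu(dy)\sum_{\gamma\in\mathcal E_x:\;y\in W(\gamma)}A(y,\gamma)F(y,\gamma)=\int\mathfrak m_x(d\gamma)\int_{W(\gamma)}F(y,\gamma)\,m^u(dy).\tag{2.3}$$
*Its mass is bounded uniformly in $x\in D_0$.*

Thus $\mathfrak m_x$ is the SRB measure transverse to the unstable manifolds, weighted by $A$. It does not depend on $\sigma$. If $\Lambda$ is a fixed point, it simply gives the mass $A$ to each of countably many extremals.

## 3 Results

Assumptions 2.1 and 2.2 are in force throughout, and $\sigma$ is small.

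### 3.1 Eigenvalues and expected hitting times

The first two statements do not need Assumption 2.4.

**Theorem 3.1 (Expected hitting times).** *We have $\sigma^C\le(1-\lambda_0)e^{H/\sigma^2}\le\sigma^{-C}$. Uniformly for $z$ in compact subsets of the basin of $\Lambda$,*
$$\mathbb E_z[\tau]=\frac{1+O(\varepsilon^\infty)}{1-\lambda_0},$$
*and $(1-\lambda_0)\tau$ converges in law to a standard exponential variable.*

**Corollary 3.2 (Bistable systems).** *Suppose that the chain recurrent set of $f$ is hyperbolic, with exactly two attractors $\Lambda_1,\Lambda_2$, both mixing. Let $B_i$ be small trapping neighbourhoods of them. Let $r_i$ be the value of $1-\lambda_0$ for $\Lambda=\Lambda_i$ and $B=B_{3-i}$. Then $K$ has exactly two eigenvalues of modulus larger than $1-cL^{-4}$, namely $1$ and $1-(r_1+r_2)[1+o(1)]$.*

### 3.2 Sharp asymptotics in any dimension

**Theorem 3.3 (Quasistationary distribution and transition rate).** *Let Assumption 2.4 hold. Uniformly for $x\in D_0$ with $V(x)+U(x)\le H+\eta/2$,*
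$$\pi_0(x)=\frac{1+O(\sigma^{2/5})}{(2\pi\sigma^2)^{s/2}}\int_{\mathcal E_x}e^{-I(\gamma)/\sigma^2}\,\mathfrak m_x(d\gamma).\tag{3.1}$$
*Let $\mathfrak m$ be the image of $\psi(x)\,dx\,\mathfrak m_x(d\gamma)$ under $I$. It is a finite measure on $[H,H+\eta]$, independent of $\sigma$, and*
$$1-\lambda_0=\frac{1+O(\sigma^{2/5})}{(2\pi\sigma^2)^{s/2}}\int e^{-t/\sigma^2}\,\mathfrak m(dt).\tag{3.2}$$

Formula (3.1) holds in particular on a fixed neighbourhood of $\Lambda$. By (3.2), the prefactor is governed by the mass of $[H,H+t]$ for $t$ of order $\sigma^2$. The next two theorems show how differently this mass can behave.

### 3.3 The Eyring–Kramers law in dimension two

**Theorem 3.4 (Escape from a strange attractor).** *Let $d=2$ and $u=1$, and let Assumption 2.4 hold. Suppose that:*

- *up to time shifts, exactly one bi-infinite optimal path $\gamma^\star$ is not an orbit of $f$;*
- *it has action $H$, and runs from $\Lambda$ to a saddle $S$ with one unstable direction;*
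- *$W^u(S)\setminus S$ is contained in the union of $\mathcal B$ and the basin of $\Lambda$.*

*Then there are periodic points $P\in\Lambda$ and $Q\in S$ such that $|\gamma^\star_j-f^jP|\to0$ as $j\to-\infty$ and $|\gamma^\star_j-f^jQ|\to0$ as $j\to+\infty$.*

*Let $\rho_P<1<\ell_P$ be the moduli of the multipliers of $P$, and $\ell_Q$ that of the unstable multiplier of $Q$. For $z$ in the basin of $\Lambda$,*
$$\mathbb E_z[\tau]=\frac{e^{H/\sigma^2}\,[1+o(1)]}{A_\star\,\sigma^{2+2\alpha}\,\Theta_P(\log\sigma^2)\,\Theta_Q(\log\sigma^2)},\qquad\alpha=\frac{\log\ell_P}{\log(1/\rho_P)}.\tag{3.3}$$
*The functions $\Theta_P,\Theta_Q$ are positive and continuous, with periods $\log(1/\rho_P)$ and $\log\ell_Q$. The function $\Theta_P$ is never constant.*

The constants are explicit. Let $y(\xi)$ and $z(\zeta)$ be the linearising parametrisations of $W^s(P)$ and $W^u(Q)$, with unit speed at $0$. With $p^\star_j=\partial_2J(\gamma^\star_{j-1},\gamma^\star_j)$, put
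$$c_-=-\lim_{j\to-\infty}\langle p_j^\star,Df^j\,y'(0)\rangle,\qquad c_+=\lim_{j\to+\infty}\langle p_j^\star,Df^j\,z'(0)\rangle.\tag{3.4}$$
These limits are nonzero, and we orient the two curves so that they are positive.

Near $P$, write $\mu=\int\nu(d\xi)\,\Delta(y(\xi),\cdot)\,m^u$, and let $\nu_P=\lim_{k\to\infty}\ell_P^k\,\nu(\rho_P^k\,\cdot)$. Then
$$\Theta_P(\log\varepsilon)=\varepsilon^{-\alpha}\int_0^\infty e^{-c_-\xi/\varepsilon}\nu_P(d\xi),\qquad\Theta_Q(\log\varepsilon)=\varepsilon^{-1}\int_0^\infty e^{-c_+\zeta/\varepsilon}\,\mathbf 1_{\mathcal B}(z(\zeta))\,d\zeta.\tag{3.5}$$
Thus $\Theta_P$ records the fractal structure of the attractor, and $\Theta_Q$ that of the basin boundary. Finally,
$$A_\star=\lim_{n\to\infty}\frac{\operatorname{Jac}_n(f^{-n}P)\operatorname{Jac}_n(Q)\prod_{j=-n}^{n-1}a(\gamma_j^\star,\gamma^\star_{j+1})}{\sqrt{\det\mathcal H_n^\star}},\tag{3.6}$$
where $\mathcal H^\star_n$ is the Hessian along $\gamma^\star$ on $[-n,n]$, with $v_{-n}\in E^u(f^{-n}P)$ and $v_n\perp E^u(f^nQ)$.

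The number $\frac12+\alpha$ is the exponent predicted for heteroclinic crises in [13], which enters the scaling law of [27]. Theorem 3.4 does not require the system to be close to a crisis.

### 3.4 Failure of power laws in dimension three

Write $\Gamma(\sigma)=(1-\lambda_0)e^{H/\sigma^2}$ for the prefactor.

**Theorem 3.5 (Prefactors without exponent).** *There are a smooth family $(f_\beta)_{\beta\in[-1,1]}$ of diffeomorphisms of a three-torus, a set $B$, and constants $0<\rho<1<\ell_-<\ell_+$, with the following properties. The chain $X_{n+1}=f_\beta(X_n)+\sigma\xi_{n+1}$ satisfies Assumptions 2.1, 2.2 and 2.4 for every $\beta$.*

*Let $\beta=\sum_{k\ge1}i_k^\star2^{-k}$ with $i_k^\star=\pm1$, and suppose that*
$$\Bigl|\sum_{j\ge1}i^\star_{k+j}2^{-j}\Bigr|\ge\frac{c}{(1+k)^2}\qquad\text{for all }k\ge0.\tag{3.7}$$
*Then, with $m=\lfloor\log\sigma^2/\log\rho\rfloor$,*
$$\log\Gamma(\sigma)=\log\sigma-\sum_{k=1}^m\log\ell_{i_k^\star}+O(\log m).\tag{3.8}$$
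*Consequently:*

1. *For a residual set of $\beta$, the ratio $\log\Gamma(\sigma)/\log\sigma$ has no limit as $\sigma\to0$.*
2. *For almost every $\beta$, there is no $\kappa\in\mathbb R$ such that $\Gamma(\sigma)=\sigma^\kappa|\log\sigma|^{O(1)}$.*

### 3.5 Discussion

Theorem 3.5 shows that the integral in (3.2) cannot in general be replaced by a power of $\sigma$, even with logarithmic or bounded oscillating corrections.

Our results have three limitations. They require uniform hyperbolicity, so they do not cover Hénon-like attractors. Assumption 2.4 is a hypothesis, and we do not study its genericity. Finally, we verify Assumption 2.2 for stroboscopic maps, but not for the first-return maps of autonomous SDEs considered in [3].

## 4 Outline of the proof

We first show that $1-\lambda_0\approx\pi_0(\psi)$, and that $\pi_0$ is very close to $\mu K_D^n$ for $n$ of order $L^4$. The density of $\mu K_D^n$ is an integral over paths of length $n$. Assumption 2.4 makes the action uniformly convex near each near-optimal path. The integral therefore splits into tubes around the elements of $\mathcal E_x$, and Laplace's method applies in each tube. Paths that linger near saddles are negligible because saddles have negative pressure.

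We use the following standard facts [9, 14, 25], in which $Z$ is a basic set.

**(H1)** The shadowing, expansivity and bounded distortion properties hold. Local invariant manifolds are uniformly smooth, and depend Hölder continuously on their base point. Any two points of $Z$ are joined, up to errors $r<1$, by an orbit in $Z$ of length at most $C\log(2/r)$.

**(H2)** For small fixed $\delta$, every $(m,\delta)$-separated set $E\subset Z$ satisfies
$$\sum_{y\in E}\operatorname{Jac}_m(y)^{-1}\le Ce^{m\mathcal P(Z)}.$$
The pressure $\mathcal P(Z)$ is zero for $\Lambda$ and negative for saddles [9, Chapter 4].

**(H3)** The conditional densities of $\mu$ on local unstable manifolds are proportional to $\Delta(y,\cdot)$. We have $\mu(\mathbb B(y,r))\ge cr^C$ for $y\in\Lambda$ and $r<1$. For Hölder functions, with their Hölder norms,
$$|\mu(\phi\cdot\phi'\circ f^n)-\mu(\phi)\mu(\phi')|\le C\theta^n\|\phi\|\|\phi'\|.$$
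The images under $f^n$ of any absolutely continuous probability measure on the basin of $\Lambda$ converge weakly to $\mu$.

**(H4)** (Newhouse–Palis [23].) Let $d=2$ and $\dim E^u=1$. If $y\in Z$ is not accumulated by $Z$ from both sides in $W^s(y)$, then $y$ lies on the unstable manifold of a periodic point of $Z$. The same holds with stable and unstable exchanged.

## 5 Estimates on the second variation

### 5.1 Uniform convexity

Let $\mathcal O$ be the compact set formed by the steps $(x,f(x))$ with $x$ in a basic set in $D$, together with the optimal steps $(x,y)$ with $x\in\overline D$. When Assumption 2.4 is not made, we keep only the first kind. A path is *admissible* if all its steps are within $\delta_0$ of $\mathcal O$.

**Lemma 5.1.** *If $\delta_0$ is small, then $c\le\mathcal H\le C$ along every admissible path, whatever its length.*

*Proof.* The upper bound is clear. Consider first paths with all steps in $\mathcal O$. Such a path is optimal or is an orbit in a basic set. In both cases it extends in both directions as a minimiser, so $\mathcal H\ge0$ on these extensions.

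Suppose that the lowest eigenvalues tend to $0$ along a sequence of such paths. Normalise the eigenvectors in the supremum norm, move their maximum to time $0$, and pass to a limit. We obtain a path with steps in $\mathcal O$ and a nonzero bounded Jacobi field $v$, which vanishes at any finite end of the path. With $\phi_j=(1-|j|/R)_+$, summation by parts gives
$$\langle\phi v,\mathcal H\phi v\rangle=-\sum_j(\phi_{j+1}-\phi_j)^2\langle v_j,\mathcal H_{j,j+1}v_{j+1}\rangle=O(1/R).\tag{5.1}$$

If there is a finite end, extend the path beyond it, and extend $v$ by zero. Since $0\le\mathcal H\le C$, (5.1) implies $\mathcal H\phi v\to0$ as $R\to\infty$. So the extended $v$ is a Jacobi field with two consecutive zeros. It vanishes identically because $\partial_1\partial_2J$ is invertible, a contradiction.

If the path is a bi-infinite orbit in a basic set, then (5.1) and (2.1) give $v_{j+1}=Df\,v_j$. This contradicts hyperbolicity. The remaining case contradicts Assumption 2.4.

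For general admissible paths, take a partition of unity $\sum_i(\phi^i)^2=1$ in time, with windows of length $R$ and slopes $O(1/R)$. Then
$$\langle v,\mathcal Hv\rangle\ge\sum_i\langle\phi^iv,\mathcal H\phi^iv\rangle-CR^{-2}|v|^2.$$
Fix $R$ large. By compactness, if $\delta_0$ is small, each window is close to a path with steps in $\mathcal O$. The lower bound follows. ∎

A *tube* is a ball for the supremum distance between paths. We record some consequences of the lemma.

A Neumann series gives $\|(\mathcal H^{-1})_{ij}\|\le C\theta^{|i-j|}$. Let $\gamma,\gamma'$ be extremals on $[i,l]$, lying in a tube of admissible paths. Their difference $v$ solves the Jacobi equation for an averaged Hessian, so
$$|v_j|\le C\bigl(\theta^{j-i}|v_i|+\theta^{l-j}|v_l|\bigr).\tag{5.2}$$

Define the *amplitude* of a finite admissible path by
$$\mathcal A(\gamma)=(\det\mathcal H)^{-1/2}\prod_ja(\gamma_j,\gamma_{j+1}).$$
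Since $d\log\det\mathcal H=\operatorname{tr}(\mathcal H^{-1}d\mathcal H)$, within such a tube we have
$$|\log\mathcal A(\gamma)-\log\mathcal A(\gamma')|\le C\sum_j|\gamma_j-\gamma'_j|.\tag{5.3}$$
Both estimates remain valid for other boundary conditions under which $\mathcal H\ge c$.

If a path is cut in two, its amplitude is comparable to the product of the two amplitudes. Indeed, the Schur complement at the cut lies between $c$ and $C$.

Along an orbit of length $m$ starting at a point $y$ of a basic set, (2.1) shows that $\mathcal A^{-2}$ is the determinant of the covariance $\sum_{j=1}^mDf^{m-j}G_j^{-1}(Df^{m-j})^\top$ of the linearised chain. Comparing $G_j^{-1}$ with a block-diagonal matrix for $E^u\oplus E^s$, we get
$$\mathcal A\asymp\operatorname{Jac}_m(y)^{-1}.\tag{5.4}$$

### 5.2 Laplace's method

**Lemma 5.2.** *Let $\Omega\subset\mathbb R^N$ be convex, with $N\le L^5$. Suppose that $c\le D^2\Phi\le C$ and $\|D^3\Phi\|\le C$ on $\Omega$, that $|D\Phi(0)|\le\varepsilon$, and that $\log F$ is $C\sqrt N$-Lipschitz. If $\Omega'\subset\Omega$ contains a ball of fixed radius around $0$, then*
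$$\int_{\Omega'}Fe^{-\Phi/\varepsilon}=\frac{(2\pi\varepsilon)^{N/2}F(0)\,e^{-\Phi(0)/\varepsilon}}{\sqrt{\det D^2\Phi(0)}}\,[1+O(\varepsilon^{1/5})].$$

*Proof.* For $|v|\le\varepsilon^{2/5}$, Taylor's formula replaces the integrand by a Gaussian, with relative error $O(\varepsilon^{1/5})$. Elsewhere $\Phi(v)-\Phi(0)\ge c|v|^2/4$. That region has relative weight at most $\varepsilon^{-CN}\exp(-c\varepsilon^{-1/5})$. ∎

The action is a sum of nearest-neighbour terms, so its third derivative is bounded independently of the length of the path. The lemma therefore applies to path integrals over admissible tubes.

### 5.3 Paths of bounded action

Fix $\delta_1\ll\delta_0$. A *stretch* near a basic set $Z$ is a path that stays within $\delta_2$ of $Z$ and satisfies $|\gamma_{j+1}-f(\gamma_j)|\le\delta_2$. Here $\delta_2$ is any constant small enough for stretches to be $\delta_1$-shadowed by orbits in $Z$.

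Let $E_m\subset Z$ be a maximal $(m,\delta_1)$-separated set. A stretch of length $m$ lies within $2\delta_1$ of the orbit of some $y\in E_m$. Keep its endpoints fixed. By uniform convexity, the action has a unique minimiser $\tilde\gamma$ in the tube of radius $\delta_0/2$ around this orbit, at $\ell^2$-distance $O(\delta_1)$ from the orbit. We call $\tilde\gamma$ the *straightened* stretch. By (5.2)–(5.4),
$$|\tilde\gamma_j-f^jy|\le C\theta^{\min(j,m-j)},\qquad\mathcal A(\tilde\gamma)\asymp\operatorname{Jac}_m(y)^{-1}.\tag{5.5}$$

**Lemma 5.3.** *A path in $\overline D$ with action at most $R$ consists of at most $C$ stretches and at most $C$ other steps, where $C=C(R,\delta_2)$.*

*Proof.* A point that is not chain recurrent has a neighbourhood which no $\delta$-pseudo-orbit visits twice, provided $\delta$ is small. Finitely many such neighbourhoods cover the points of $\overline D$ at distance at least $\delta_2$ from the basic sets. Choose a common $\delta\le\delta_2$. At most $CR/\delta^2$ steps have an error larger than $\delta$. Between two such steps, each of these neighbourhoods is visited at most once. ∎

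We also note two properties of near-optimal paths ending in $D_0$, valid for small $\eta$.

First, their steps satisfy $V(\gamma_j)+J(\gamma_j,\gamma_{j+1})+U(\gamma_{j+1})\le H+\eta$. They are therefore as close to optimal steps as we wish.

Second, these paths keep a fixed distance from $B$. Indeed, a path that comes close to $B$ has already spent the action $H$. With the remaining action $\eta$ it cannot return to $D_0$. We take $\delta_1$ much smaller than this distance.

## 6 A priori estimates

This section does not use Assumption 2.4. We put $n_1=\lceil L^2\rceil$ and $n_0=\lceil L^4\rceil$.

### 6.1 Upper bounds on iterated kernels

For $n\le2n_0$, Assumption 2.2(a) shows that paths of action at least $R$ contribute at most
$$\varepsilon^{-Cn}e^{-R/\varepsilon}=e^{-(R-o(1))/\varepsilon}\tag{6.1}$$
to $k_D^n(z,x)$.

**Proposition 6.1.** *Let $N$ be a neighbourhood of $\Lambda$, and let $m\le n\le2n_0$. The paths with at least $m$ points outside $N$ contribute at most*
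$$\varepsilon^{-C}e^{-cm}e^{-(V(x)-V(z))_+/\varepsilon}\tag{6.2}$$
*to $k_D^n(z,x)$. If moreover $n\ge n_1$, then*
$$k_D^n(z,x)\le\varepsilon^{-C}e^{-V(x)/\varepsilon}\bigl(1+e^{-cn}e^{V(z)/\varepsilon}\bigr).\tag{6.3}$$

*Proof.* By (6.1), we may assume that the action is at most $\max V+1$. Apply Lemma 5.3, with $\delta_2$ so small that stretches near $\Lambda$ lie in $N$. There are at most $Cn^C$ choices for the times and basic sets of the stretches.

Fix the endpoints of a stretch of length $l$ near $Z$, and integrate over its interior points. By Lemma 5.2, (5.5) and (H2), the result is at most
$$C\varepsilon^{-d/2}e^{l\mathcal P(Z)}\max_{\tilde\gamma}e^{-I(\tilde\gamma)/\varepsilon},$$
where the maximum runs over the straightened stretches with these endpoints. For the boundedly many other steps, use Assumption 2.2(a).

The saddle stretches have total length at least $m-C$. Every path from $z$ to $x$ has action at least $(V(x)-V(z))_+$. This proves (6.2).

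If fewer than $n/2$ points lie outside $N$, and $N$ is small, there is a stretch near $\Lambda$ of length at least $cn$. Its straightened version passes within $\varepsilon$ of $\Lambda$. The straightened path thus has action at least $V(x)-C\varepsilon$. Together with (6.2) for $m=n/2$, this gives (6.3). ∎

### 6.2 Positivity and relaxation

**Lemma 6.2.** *For each $\varrho\ge1$ there is $c>0$ such that, if $\operatorname{dist}(z,\Lambda)\le\varrho\sigma$, then*
$$k_D^{n_1}(z,x)\ge c\,\sigma^{-d}\mu(\mathbb B(x,\sigma))\qquad\text{for all }x\in D.$$

*Proof.* We may assume $\operatorname{dist}(x,\Lambda)\le\sigma$. Choose $z'\in\Lambda$ within $\varrho\sigma$ of $z$, and let
$$E=\{y\in\Lambda:\ |y-z'|\le2\sigma,\ |f^{n_1}y-x|\le3\sigma\}.$$
Let $E'$ be a maximal $(n_1,\delta_1)$-separated subset of $E$, and put $\Xi=\sum_{y\in E'}\operatorname{Jac}_{n_1}(y)^{-1}$.

The tubes of radius $\delta_1/3$ around the orbits of $E'$ are disjoint. Each contains a path from $z$ to $x$ of action $O(\varepsilon)$. Hence Lemma 5.2 and (5.5) give $k_D^{n_1}(z,x)\ge c\sigma^{-d}\Xi$.

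It remains to bound $\Xi$ from below. Partition $\Lambda$ near $z'$ into local unstable manifolds $W_y$, with quotient measure $\hat\mu$. The points of $W_y\cap E$ that follow a given orbit of $E'$ are mapped by $f^{n_1}$ into the intersection of one local unstable manifold with $\mathbb B(x,3\sigma)$. Thus $m^u(W_y\cap E)\le C\sigma^u\Xi$.

Let $\phi_1$ be a cutoff equal to $1$ on $\mathbb B(z',\sigma)$ and supported in $\mathbb B(z',2\sigma)$. Let $\phi'$ be a cutoff equal to $1$ on $\mathbb B(x,2\sigma)$ and supported in $\mathbb B(x,3\sigma)$. Put
$$\phi_2(y)=\bigl(1-2\operatorname{dist}(z',W_y)/\sigma\bigr)_+,\qquad\phi=\phi_1\phi_2.$$
The Hölder norms of $\phi,\phi'$ are at most $\varepsilon^{-C}$, and their integrals are at least $\varepsilon^C$. By (H3),
$$\tfrac12\mu(\phi)\mu(\phi')\le\mu(\phi\cdot\phi'\circ f^{n_1})\le C\sigma^u\,\Xi\int\phi_2\,d\hat\mu\le C\,\Xi\,\mu(\phi).$$
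So $\Xi\ge c\mu(\phi')$, as required. ∎

**Proposition 6.3.** *Let $\tilde K$ be the kernel on $D$ of the chain restarted with law $\mu$ whenever it hits $B$. Then*
$$\sup_{z\in D}\|\delta_z\tilde K^{n_0}-\pi_0\|_{\rm TV}=O(\varepsilon^\infty).\tag{6.4}$$
*Moreover, uniformly in $x\in D$,*
$$\pi_0(x)\le\varepsilon^{-C}e^{-V(x)/\varepsilon},\qquad|\pi_0(x)-\mu K_D^{2n_0}(x)|=O(\varepsilon^\infty)\,e^{-V(x)/\varepsilon},\tag{6.5}$$
*and $\pi_0\ge\varepsilon^C$ within distance $\sigma/2$ of $\Lambda$.*

*Proof.* Let $N$ be a small trapping neighbourhood of $\Lambda$. The probability of leaving $N$ in one step is at most $e^{-c/\varepsilon}$. Evaluating $\pi_0K_D=\lambda_0\pi_0$ on $N$ gives $1-\lambda_0\le e^{-c/\varepsilon}$. Consequently $\|\pi_0\tilde K^n-\pi_0\|_{\rm TV}\le2ne^{-c/\varepsilon}$.

By (6.2), the restarted chain enters $N$ before time $n_1$ and stays there until time $2n_1$, with probability $1-O(\varepsilon^\infty)$. While it is there, for a fixed large $l$,
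$$\mathbb E[\operatorname{dist}(X_{j+l},\Lambda)]\le\tfrac12\mathbb E[\operatorname{dist}(X_j,\Lambda)]+C\sigma.$$
So for large $\varrho$, at time $2n_1$ it is within $\varrho\sigma$ of $\Lambda$ with probability at least $1/2$.

The function $\sigma^{-d}\mu(\mathbb B(x,\sigma))$ has an integral independent of $\sigma$. Lemma 6.2 therefore gives a Doeblin condition for $\tilde K^{3n_1}$, with a constant independent of $\sigma$. This proves (6.4).

We also see that $\pi_0$ gives mass at least $1/3$ to the $\varrho\sigma$-neighbourhood of $\Lambda$. The lower bound on $\pi_0$ follows from $\pi_0\ge\pi_0K_D^{n_1}$, Lemma 6.2 and (H3).

Let $Y=\sup(e^{V/\varepsilon}\pi_0)$, which is finite. The relation $\pi_0=\lambda_0^{-n_0}\pi_0K_D^{n_0}$ and (6.3) give $Y\le\varepsilon^{-C}(1+e^{-cn_0}Y)$. Hence $Y\le\varepsilon^{-C}$. By (6.3), the density of $\mu K_D^{n_0}$ obeys the same bound as $\pi_0$.

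Thus $\pi_0-\mu K_D^{n_0}$ is bounded in absolute value by $\varepsilon^{-C}e^{-V/\varepsilon}$. Its total variation is $O(\varepsilon^\infty)$ by (6.4). Applying $K_D^{n_0}$ to it and using (6.3) once more completes the proof of (6.5). ∎

### 6.3 Lower bound and flux

**Proposition 6.4.** *For $x\in D_0$ with $V(x)+U(x)\le H+\eta/2$,*
$$\pi_0(x)\ge\varepsilon^Ce^{-V(x)/\varepsilon}.\tag{6.6}$$
*Furthermore,*
$$1-\lambda_0=\pi_0(\psi)[1+O(\sigma)],\qquad\varepsilon^C\le\pi_0(\psi)e^{H/\varepsilon}\le\varepsilon^{-C}.\tag{6.7}$$

*Proof.* Take a path from $\Lambda$ to $x$ of action at most $V(x)+\varepsilon$, and straighten its stretches. By (5.5), each stretch then lies within $\varepsilon$ of its basic set, except for $CL$ steps at either end. Use (H1) to replace its middle part by an orbit of length at most $CL$. We obtain a near-optimal path of length $n\le CL$ and action at most $V(x)+C\varepsilon$.

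Integrate over the paths that end at $x$ and stay within $\sigma/2$ of this one. By symmetry, their mean action is at most $V(x)+Cn\varepsilon$. Jensen's inequality and the lower bound on $\pi_0$ near $\Lambda$ give
$$\pi_0(x)\ge\pi_0K_D^n(x)\ge\varepsilon^Cc^ne^{-V(x)/\varepsilon}.$$
This is (6.6).

Next, an optimal step $(x,y)$ with $y\in\mathcal B$ satisfies $y=f(x)$. Indeed, $U=0$ near $y$, so $y$ is a local minimum of $J(x,\cdot)$, and Assumption 2.2(c) applies.

By compactness, there is an optimal step from $\overline D$ to some $y\in B$. Then $V=H$ along the backward orbit of $y$, and $\psi(f^{-1}y)+\psi(f^{-2}y)=1$. So $\psi>0$ at a point where $V=H$. Integrating (6.6) over a ball of radius $\varepsilon$ gives the lower bound on $\pi_0(\psi)$. The upper bound follows from (6.5).

Quasistationarity gives
$$\pi_0(K\chi-\chi)=(1-\lambda_0)(1-\pi_0(\chi)).$$
Let $B'=f^{-2}(B)$. From $B'$, the chain hits $B$ within three steps with probability at least $1/2$, so $\pi_0(B')\le6(1-\lambda_0)$. On $B'$ we have $K\chi-\chi=\psi+O(\sigma)$.

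Outside $B'$, both $\chi$ and $\psi$ vanish. By the above remark on optimal steps, $V(x)+J(x,y)\ge H+c$ for $x\notin B'$ and $y\in\operatorname{supp}\chi$. So the complement of $B'$ contributes at most $\varepsilon^{-C}e^{-(H+c)/\varepsilon}$. This proves (6.7). ∎

## 7 The measure on extremals

In this section we prove Proposition 2.5, together with two quantitative estimates. Choose $\eta_1$ small depending on $\delta_1$, and then $\eta$ small depending on $\eta_1$.

The *duration* $T(\gamma)$ of $\gamma\in\mathcal E_x$ is the least $T\ge0$ such that the action spent before time $-T$ is at most $\eta_1$. For $j>-T$, near-optimality gives $V(\gamma_j)>\eta_1-\eta$.

Before time $-T$, the path is a stretch near $\Lambda$. Shadowing and (5.2) provide $y\in\Lambda$ with
$$|\gamma_j-f^jy|\le\delta_1\theta^{|j|-T}\qquad\text{for }j\le-T.\tag{7.1}$$
Thus $W(\gamma)=W^u(y)$. Also by (5.2), distinct elements of $\mathcal E_x$ are at supremum distance at least $\delta_0/2$. In particular, each unstable manifold corresponds to at most countably many extremals.

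### 7.1 Convergence of the weights

Let $y$ satisfy (7.1), and let $n\ge T$. We first check that $\mathcal H_n\ge c$. Continue the path before time $-n$ by the orbit of $y$, and continue a variation by $Df^{-i}v_{-n}$. This continuation is square summable since $v_{-n}\in E^u$. By (2.1), it changes the quadratic form by $O(\delta_1)|v_{-n}|^2$ only. So Lemma 5.1 applies.

Up to the factor $(2\pi)^{s/2}$, the weight $A_n$ is a Gaussian integral. One starts with $\operatorname{Jac}_n(f^{-n}y)$ times Lebesgue measure on $E^u(f^{-n}y)$. One then applies, step by step, the kernels
$$(2\pi)^{-d/2}a\exp\bigl(-\tfrac12D^2J[(v,v'),(v,v')]\bigr),\tag{7.2}$$
and evaluates the resulting density at $0$.

Let $T\le n'<n$. Before time $-n'$, replace the coefficients in (7.2) by those along the orbit of $y$. As in (5.3), this changes $\log A_n$ by $O(\theta^{n'-T})$. By (2.1), the new kernels are those of the linearised Markov chain.

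At time $-n'$, these kernels produce $\operatorname{Jac}_{n'}(f^{-n'}y)$ times the product of Lebesgue measure on $E^u$ and a centred Gaussian law on $(E^u)^\perp$. The action of $Df$ on the quotient by $E^u$ contracts exponentially. So the covariance of this law is uniformly nondegenerate, and it is within $O(\theta^{n-n'})$ of a limit that depends continuously on the base point.

Take $n'$ halfway between $T$ and $n$, and compare $A_n$ with $A_{n+1}$. We find that the limit (2.2) exists, and that
$$A_n(y,\gamma)=A(y,\gamma)[1+O(\theta^{n-T})],\qquad A(y,\gamma)\asymp\operatorname{Jac}_T(f^{-T}y)\,\mathcal A(\gamma|_{[-T,0]}).\tag{7.3}$$
For any other $y'\in W(\gamma)$, the distance between $E^u(f^{-n}y)$ and $E^u(f^{-n}y')$ tends to zero. Hence
$$A(y',\gamma)=A(y,\gamma)/\Delta(y,y').\tag{7.4}$$

### 7.2 Construction of $\mathfrak m_x$

Let $w(\cdot,\gamma)$ be the uniform probability density, with respect to $m^u$, on
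$$\{y\in W(\gamma):\ |\gamma_j-f^jy|\le2\delta_1\text{ for all }j\le-T(\gamma)\}.$$
By bounded distortion, $w(y,\gamma)\le C/\operatorname{Jac}_T(f^{-T}y)$. Define
$$\int g\,d\mathfrak m_x=\int\mu(dy')\sum_{\gamma:\;y'\in W(\gamma)}w(y',\gamma)A(y',\gamma)g(\gamma).\tag{7.5}$$
The sum is measurable, since the relation $y'\in W(\gamma)$ is Borel with countable sections. Any measure satisfying (2.3) is given by (7.5), which proves uniqueness.

On pairs of points in the same unstable manifold, we have
$$\mu(dy')\,m^u(dy)=\Delta(y,y')\,\mu(dy)\,m^u(dy').$$
For pairs in one local unstable manifold, this is (H3). It extends to all pairs, because both sides transform in the same way under $f\times f$.

Now apply (7.5) to $g(\gamma)=\int F(y,\gamma)\,m^u(dy)$, and use this identity and (7.4). The density $w$ integrates to $1$, and we obtain (2.3).

### 7.3 Tail of the duration

We claim that
$$\mathfrak m_x\{T=m\}\le Ce^{-cm}.\tag{7.6}$$
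By (7.3) and (7.5), the left-hand side is at most $C\sup_y\sum_\gamma\mathcal A(\gamma|_{[-m,0]})$. The sum runs over the extremals of duration $m$ that stay within $2\delta_1$ of the orbit of $y$ until time $-m$.

After that time they avoid a fixed neighbourhood of $\Lambda$. Apply Lemma 5.3 with a correspondingly small $\delta_2$. It splits them into boundedly many stretches near saddles and boundedly many other steps.

Encode $\gamma$ by the following data: the times of this splitting, a shadowing point of $E_l$ for each stretch of length $l$, and a nearest point of a fixed $\delta_1$-net at each other time. Two extremals with the same code are at distance at most $4\delta_1$, so they coincide.

The stretches of $\gamma$ are extremals, hence already straightened. By (5.5), (H2) and the cutting property of amplitudes, the sum is at most $C(1+m)^Ce^{-cm}$. This proves (7.6), and completes the proof of Proposition 2.5. ∎

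## 8 Last steps of the proofs

### 8.1 Proof of Theorem 3.1 and Corollary 3.2

The bounds on $1-\lambda_0$ are contained in (6.7).

Let $E=\sup_z\mathbb E_z[\tau]$, which is finite because $k>0$. Since $K_D\le\tilde K$, (6.4) gives
$$E\le n_0+(1-\lambda_0)^{-1}+O(\varepsilon^\infty)E.$$
So $E\le2/(1-\lambda_0)$.

For $z$ in a compact subset of the basin of $\Lambda$, the probability of $\{\tau\le n_0\}$ is exponentially small. Hence $\delta_zK_D^{n_0}$ is $O(\varepsilon^\infty)$-close to $\pi_0$ in total variation. The Markov property at time $n_0$ gives both the mean and the limit law. This proves the theorem.

For the corollary, let $\pi_1,\pi_2$ be the two quasistationary distributions. By (6.2), from any starting point the chain is in $B_1\cup B_2$ at time $n_0$, with probability $1-o(1)$. Therefore, uniformly in $z$ and in total variation,
$$\delta_zK^{2n_0}=q(z)\pi_1+(1-q(z))\pi_2+o(1).$$
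Here $0\le q\le1$, and we may take $q=1$ on $B_1$ and $q=0$ on $B_2$.

Since $\pi_i(B_i)\to1$, the operator $K^{2n_0}$ is $o(1)$-close to a projection of rank two and norm one. It thus has two eigenvalues near $1$, and the rest of its spectrum is near $0$. The two corresponding eigenvalues of $K$ are $1$, which is simple, and a real number $\lambda$.

Let $\phi$ be a real eigenfunction for $\lambda$, with oscillation $1$. Its stationary mean is zero, so $\|\phi\|_\infty\le1$. With $\phi_i=\pi_i(\phi)$, we get $\phi=q\phi_1+(1-q)\phi_2+o(1)$. Hence $|\phi_1-\phi_2|\to1$.

Integrating $K\phi=\lambda\phi$ against $\pi_i$ gives
$$(1-\lambda)\phi_i=r_i\,(\phi_i-\phi_{3-i}+o(1)),\qquad i=1,2.$$
Subtracting these two relations yields the claim. ∎

### 8.2 Proof of Theorem 3.3

Let $n=2n_0$. By (6.5) and (6.6), it suffices to prove (3.1) for $\mu K_D^n(x)$, up to additive errors $O(\varepsilon^\infty)e^{-V(x)/\varepsilon}$.

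This quantity is an integral over paths $\mathbf x$ that start from a point $z\in\Lambda$ at time $-n$ and end at $x$. Extend each of them by the backward orbit of $z$. For $\gamma\in\mathcal E_x$ with $T(\gamma)\le n/2$, let $\mathcal T(\gamma)$ be the set of these paths lying within $\delta_1$ of $\gamma$. These tubes are disjoint and lie in $D$.

*Paths outside the tubes are negligible.* A path that is not near-optimal has action at least $V(x)+\eta/2$, and (6.1) applies.

Let $\mathbf x$ be near-optimal. Consider its square summable perturbations of norm at most $\delta_0/2$, with the endpoint $x$ fixed. On this ball the action is uniformly convex, and it is at least $V(x)\ge I(\mathbf x)-\eta$. Its gradient at $\mathbf x$ is therefore $O(\sqrt\eta)$. So there is an extremal $\gamma\in\mathcal E_x$ within $C\sqrt\eta<\delta_1$ of $\mathbf x$.

If $T(\gamma)>n/2$, then $\mathbf x$ has at least $n/2$ points where $V>\eta_1/2$. Such paths are negligible by (6.2).

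*Contribution of the tubes.* Apply (2.3) to the point $f^nz$, which has law $\mu$, and change variables back to $z$. The union of the tubes contributes
$$\int_{\{T\le n/2\}}\mathfrak m_x(d\gamma)\int_{\mathcal T(\gamma)}\frac{\operatorname{Jac}_n(z)}{A(f^nz,\gamma)}\prod_{j=-n}^{-1}k(x_j,x_{j+1})\;m^u(dz)\,dx_{-n+1}\cdots dx_{-1},\tag{8.1}$$
where $x_{-n}=z$ and $x_0=x$.

Let $y$ satisfy (7.1). In $\mathcal T(\gamma)$, the point $z$ lies on $W^u_{\rm loc}(f^{-n}y)$, which we write as a graph over $E^u$. The action is uniformly convex in these coordinates. This follows as in Section 7.1, since the curvature of the graph adds only $O(\delta_1)$ to the Hessian.

At the point $(f^{-n}y,\gamma_{-n+1},\dots,\gamma_{-1})$, the action, its gradient and its Hessian equal $I(\gamma)$, $0$ and $\mathcal H_n$, up to errors $O(\theta^{n/2})$. By (7.4), the quotient in (8.1) equals
$$\frac{\operatorname{Jac}_n(f^{-n}y)}{A(y,\gamma)}\,\Delta(f^{-n}y,z),$$
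whose logarithm is uniformly Lipschitz in $z$.

There are $u+(n-1)d$ variables and $n$ kernels. By Lemma 5.2, the inner integral in (8.1) is
$$(2\pi\varepsilon)^{-s/2}\,\frac{A_n(y,\gamma)}{A(y,\gamma)}\,e^{-I(\gamma)/\varepsilon}\,[1+O(\varepsilon^{1/5})].$$
The ratio $A_n/A$ is $1+O(\varepsilon^\infty)$ by (7.3). Since $I(\gamma)\ge V(x)$, the bound (7.6) allows us to remove the restriction on $T$. This proves (3.1).

To obtain (3.2), integrate against $\psi$ and use (6.7). On the support of $\psi$ we have $U=0$. The points with $V(x)>H+\eta/2$ are negligible on both sides. ∎

### 8.3 Proof of Theorem 3.4

By shadowing and (5.2), $\gamma^\star$ converges exponentially to the orbit of some $y^\star\in\Lambda$ in the past, and of some $z^\star\in S$ in the future. Let $y(\xi)$ and $z(\zeta)$ parametrise $W^s(y^\star)$ and $W^u(z^\star)$, with unit speed at $0$. We only consider values of $\xi$ with $y(\xi)\in\Lambda$.

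**Step 1: a family of extremals.** Let $\xi,\zeta$ be small. Suppose either that $f^nz(\zeta)\in f^{-2}(B)\setminus B$, or that $z(\zeta)\in S$ and $n=\infty$. In the first case, the hypothesis on $W^u(S)$ implies that the orbit stays near $S$, except for boundedly many final steps. Let $e$ be a unit normal to the unstable curve at $f^nz(\zeta)$.

Consider the path that follows the orbit of $y(\xi)$, then $\gamma^\star$ on a long fixed time interval, and then the orbit of $z(\zeta)$ until time $n$. We minimise the action in a tube around it. If $n<\infty$, the endpoint is free to move along the normal line $f^nz(\zeta)+te$.

The Hessian is still uniformly positive with this free end. Indeed, the normal component of the linearised dynamics contracts. So (2.1) gives $\langle v,\mathcal Hv\rangle\ge c|v_n|^2$ for variations supported on the final orbit. Lemma 5.1 gives $\langle v,\mathcal Hv\rangle\ge c|v|^2-C|v_n|^2$. Combine these two bounds, and use a partition of unity in time as in that lemma.

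Call the minimiser $\gamma$ and its action $\mathcal S_n(\xi,\zeta)$. Then $\mathcal S_n\ge H=\mathcal S_\infty(0,0)$. As in (5.2),
$$|\gamma_j-f^jy(\xi)|\le C\theta^{|j|}\quad(j\le0),\qquad|\gamma_j-f^jz(\zeta)|\le C\theta^j\quad(0\le j\le n).\tag{8.2}$$
As $(\xi,\zeta)\to0$, we have $n\to\infty$ and $\gamma\to\gamma^\star$ pointwise.

**Step 2: expansion of the action.** We claim that, uniformly in $n$,
$$\mathcal S_n(\xi,\zeta)=H+c_-\xi+c_+\zeta+o(|\xi|+|\zeta|),\tag{8.3}$$
where $c_\pm$ are given by (3.4) and are nonzero.

Put $p_j=\partial_2J(\gamma_{j-1},\gamma_j)=-\partial_1J(\gamma_j,\gamma_{j+1})$ and $\omega_j=\gamma_{j+1}-f(\gamma_j)$. The momenta $p_j$ do not vanish, by Assumption 2.2(c). At fixed small $\omega$, the derivative of $x\mapsto J(x,f(x)+\omega)$ is $O(|\omega|^2)$. Hence, for large $|j|$,
$$p_j=Df(\gamma_j)^\top p_{j+1}+O(|p_{j+1}|^2),\qquad|p_j|\asymp|\omega_j|=O(\theta^{|j|}).$$

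Let $R$ be large. For $j\le-R$, the covector $p_j$ nearly annihilates $E^u$, since otherwise it would grow exponentially as $j\to-\infty$. So $|\langle p_j,v\rangle|\asymp|p_j||v|$ for $v$ in a narrow cone around $E^s$. If vectors in this cone satisfy $v_{j+1}=(Df(\gamma_j)+O(\alpha_j))v_j$, we obtain
$$\langle p_{j+1},v_{j+1}\rangle=\langle p_j,v_j\rangle\,[1+O(\alpha_j+\theta^{|j|})].\tag{8.4}$$
Applied to $\gamma^\star$ and $Df^jy'(0)$, this shows that $c_-$ exists and is nonzero.

Let $\xi'\ne\xi$ be another small value. We construct a competitor for $\mathcal S_n(\xi',\zeta)$. Put $d_j=f^jy(\xi')-f^jy(\xi)$ and fix a small $\kappa>0$. Let $m$ be the least positive integer with $|d_{-m}|\ge\kappa$. Below, $o(1)$ refers to $\xi,\xi',\zeta\to0$ at fixed $R$ and $\kappa$. In this limit $m\to\infty$.

Take a segment through $\gamma_{-R}$ in the stable direction, and pull it back by the maps $f+\omega_j$. We obtain curves through the $\gamma_j$, tangent to the stable cones. Since $\omega_j$ decays, the curve at time $-m$ is locally $o(1)$-close to $W^s_{\rm loc}(f^{-m}y(\xi))$. It therefore meets $W^u_{\rm loc}(f^{-m}y(\xi'))$ at a point $\gamma_{-m}+v_{-m}$, with $v_{-m}=d_{-m}+o(1)$.

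Define the competitor $\tilde\gamma$ in three parts:

- before time $-m$, it is the backward orbit of this point under $f$;
- from time $-m$ to time $-R$, it is its forward orbit $\gamma_j+v_j$ under the maps $f+\omega_j$;
- after time $-R$, it equals $\gamma$.

The first part costs nothing, and the second uses the same noise as $\gamma$. Thus
$$I(\tilde\gamma)-I(\gamma)\le C\sum_{j=-m}^{-R-1}|p_j|^2|v_j|-\langle p_{-R},v_{-R}\rangle+C|v_{-R}|^2.\tag{8.5}$$

The sums of $|v_j|$ and of $|d_j|$ over $[-m,-R]$ are $O(\kappa)$. Apply (8.4) to both sequences, and compare them at time $-m$. For all $j\in[-m,-R]$, we get
$$\langle p_j,v_j\rangle=\langle p_{-R},d_{-R}\rangle[1+O(\kappa+\theta^R)+o(1)]=-c_-(\xi'-\xi)[1+O(\kappa+\theta^R)+o(1)].$$
Inserting this in (8.5) gives
$$\mathcal S_n(\xi',\zeta)-\mathcal S_n(\xi,\zeta)\le c_-(\xi'-\xi)+[O(\kappa+\theta^R)+o(1)]\,|\xi'-\xi|.$$
Now exchange $\xi$ and $\xi'$, and let $\kappa\to0$ and $R\to\infty$. We obtain $\mathcal S_n(\xi,\zeta)=\mathcal S_n(0,\zeta)+c_-\xi+o(|\xi|)$.

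The same argument with time reversed compares $\mathcal S_n(0,\zeta)$ with $\mathcal S_\infty(0,0)$. Local stable manifolds now take the place of local unstable ones. Two points change when an end is finite.

First, the curve from which the competitor continues at zero cost is the preimage, at time $m$, of the normal segment. It is tangent to the stable cones, because $n-m$ is large when $\kappa$ is small.

Second, the cone condition on $p_j$ follows from the free-end condition $\langle p_n,e\rangle=0$, by backward invariance of the cone. This proves (8.3).

**Step 3: periodicity.** Orient the curves so that $c_\pm>0$. Since $\mathcal S_n\ge H$, (8.3) shows that near $0$,
$$y(\xi)\in\Lambda\ \Rightarrow\ \xi\ge0,\qquad z(\zeta)\in S\cup\mathcal B\ \Rightarrow\ \zeta\ge0.$$
By (H4), $y^\star\in W^u(P)$ and $z^\star\in W^s(Q)$ for periodic points $P,Q$. We may therefore take $y^\star=P$ and $z^\star=Q$ from the start, with the linearising parametrisations.

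**Step 4: change of variables.** Consider extremals ending in $\operatorname{supp}\psi$, whose actions tend to $H$. Each has a step of cost at least $c$, needed to leave a neighbourhood of $\Lambda$. Shift this step to time $0$. Any pointwise limit is optimal and is not an orbit, so it is a shift of $\gamma^\star$.

These extremals thus follow $\gamma^\star$ on long time intervals, and spend a vanishing action elsewhere. By the hypothesis on $W^u(S)$, they then stay near $S$ until boundedly many steps before their end.

By shadowing, each of them has unique small parameters $(\xi,\zeta,t)$ and a unique final time $n$. It is the minimiser in the tube of Step 1, with endpoint $x=f^nz(\zeta)+te$. All other extremals have action at least $H+c$, and are negligible in (3.2).

In these coordinates,
$$dx=|\partial_\zeta f^nz(\zeta)|\,[1+O(t)]\,d\zeta\,dt.$$
By (2.3), (7.4) and the invariance of $\mu$, for given $n,\zeta,t$ we have
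$$\mathfrak m_x(d\gamma)=\frac{A(f^ny(\xi),\gamma)}{\operatorname{Jac}_n(y(\xi))}\,\nu(d\xi).$$

Integrate over $t$ by Laplace's method. This cancels the factor $(2\pi\varepsilon)^{-1/2}$ in (3.2). By Schur's formula, it turns the determinant into that of the Hessian with free normal end. The critical value of $t$ tends to $0$ by (8.2), and $\sum_n\psi(f^nz(\zeta))=\mathbf 1_{\mathcal B}(z(\zeta))$. The remaining amplitude is
$$\lim_{m\to\infty}\frac{\operatorname{Jac}_m(f^{-m}y(\xi))\,|\partial_\zeta f^nz(\zeta)|\,\prod_{j=-m}^{n-1}a(\gamma_j,\gamma_{j+1})}{\sqrt{\det\mathcal H}},\tag{8.6}$$
where $\gamma$ is the minimiser of Step 1, and $\mathcal H$ acts on variations with $v_{-m}\in E^u$ and $v_n\in\mathbb Re$.

**Step 5: convergence of the amplitude.** We show that (8.6) tends to $A_\star$. Outside $[-R,R]$, replace the kernels (7.2) by those along the two orbits in (8.2). The relative error is $O(\theta^R)$.

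The past can be integrated out as in Section 7.1. The result is continuous in $\xi$.

Let $\mathbf t_j$ be the unit tangent to the unstable curve at $f^jz(\zeta)$. Integrating out the future, together with its Jacobian factor, gives the density at $0$ of
$$\langle\mathbf t_n,v_n\rangle\big/|Df^{n-R}\mathbf t_R|$$
for the linearised chain started at $v_R$.

The mean and variance of this Gaussian variable are expressed through the covectors $(Df^{n-j})^\top\mathbf t_n/|Df^{n-j}\mathbf t_j|$. These covectors are bounded. By cone contraction, for fixed $j$ they converge, as $\zeta\to0$, to the covector that annihilates $E^s(f^jQ)$ and equals $1$ on the unit unstable vector. The series giving the variance is dominated by a geometric series.

We are left with a finite-dimensional Gaussian integral whose coefficients converge. The same computation applies to $\gamma^\star$, with the same limiting coefficients. Letting $R\to\infty$ shows that the limit (3.6) exists and is positive, and that (8.6) tends to it.

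**Step 6: self-similarity.** We have obtained
$$1-\lambda_0=[A_\star+o(1)]\,e^{-H/\varepsilon}\iint e^{-[c_-\xi+c_+\zeta+o(\xi+\zeta)]/\varepsilon}\,\mathbf 1_{\mathcal B}(z(\zeta))\,\nu(d\xi)\,d\zeta,\tag{8.7}$$
where the integral runs over a small square in the positive quadrant.

The open set $\{\zeta:z(\zeta)\in\mathcal B\}$ is nonempty, by the lower bound in Theorem 3.1. The set $\{\xi:y(\xi)\in\Lambda\}$ accumulates at $0$, since $\Lambda$ is an infinite basic set. Both sets are one-sided and invariant. So the corresponding multipliers are positive, and the sets are invariant under multiplication by $\ell_Q$ and $\rho_P$ respectively.

Let $q$ be the period of $P$. Invariance of $\mu$ gives
$$\nu(\rho_P\,d\xi)=\nu(d\xi)/\operatorname{Jac}_q(y(\xi)),\qquad\operatorname{Jac}_q(y(\xi))=\ell_P+O(\xi^c).$$
So $\nu_P$ exists and satisfies $\nu_P(\rho_P\,\cdot)=\ell_P^{-1}\nu_P$. Moreover $d\nu/d\nu_P\to1$ at $0$.

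It follows that the functions (3.5) are positive, continuous and periodic, with the stated periods. To remove the error in the exponent of (8.7), bound the integral above and below using the slopes $(1\pm\delta)c_\pm$, and let $\delta\to0$. With Theorem 3.1, this proves (3.3).

If $\Theta_P$ were constant, uniqueness of Laplace transforms would give $\nu_P(d\xi)=c\,\xi^{\alpha-1}d\xi$. Then $\Lambda$ would contain a stable arc, and hence an open set. The curve $W^u(P)$ is dense in $\Lambda$, so it would enter this open set. This is impossible, because $\Lambda$ accumulates on $W^u(P)$ from one side only. ∎

### 8.4 Proof of Theorem 3.5

The example is a bistable circle map, weakly driven by an Anosov map. In this section $\eta$ denotes the coupling constant, and the other auxiliary symbols are also defined afresh.

**Step 1: the base.** On $\mathbb T^2=\mathbb R^2/100\mathbb Z^2$, take a high power $\mathsf A$ of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\ell\ge20$ and $1/\ell$. Let $(\vartheta,w)$ be orthonormal coordinates near $0$, along its unstable and stable directions.

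These directions are irrational. So for large $\ell$ there are $c_0,t\in[0.4,0.6]$ such that $(\ell c_0,-t)$ are the coordinates of a lattice vector. Put
$$R=[-2,2]^2,\qquad R_\pm=\{|\vartheta\mp c_0|\le6/\ell,\ |w|\le2\}.$$

Let $\ell_-=\ell$, and let $\ell_+$ be slightly larger. Add to $\mathsf A$ a $C^2$-small displacement in the unstable direction, so as to obtain an Anosov map $g$ with
$$g(\vartheta,w)=\bigl(\ell_i(\vartheta-ic_0),\ w/\ell+it\bigr)\qquad\text{on }R_i,\quad i=\pm1.\tag{8.8}$$

Let $(Y_n)$ be the noisy base chain, started from the SRB measure of $g$. For $n\ge1$, $r\in\{1,2\}$ and every interval $E\subset[-2,2]$,
$$\mathbb P\{Y_n\in E\times[-r,r]\}\asymp|E|.\tag{8.9}$$
To see this, consider densities whose logarithmic derivative along unstable lines is bounded by a large constant $C$. This class is preserved by convolution. It is also preserved by $g$, which maps unstable lines to unstable lines and expands them.

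Translating such a density by $h$ along these lines multiplies it by at most $e^{C|h|}$. This inequality passes to the SRB measure by (H3), and then to the law of each $Y_n$. Finitely many such translates of a fixed rectangle cover the torus, and (8.9) follows.

**Step 2: the fibre and the coupling.** Put $\rho=1/(2\ell)$ and $\kappa=\rho/6$. Let $h$ be an orientation-preserving diffeomorphism of $\mathbb R/100\mathbb Z$, whose only fixed points are hyperbolic sinks $0,20$ and hyperbolic sources $1,80$. We require
$$h(\zeta)=\max\{\rho\zeta,\,2\zeta-1\}\qquad\text{on }[-2,8],$$
except on a very small interval where the corner is smoothed. Let $B=\mathbb T^2\times[7,21]$, and let $\chi$ depend on $\zeta$ only.

With $v^2=(1-\rho^2)^{-1}+\frac13$, the optimal path of the fibre map is
$$\zeta^\star_j=\frac{\rho^{-j}}{(1-\rho^2)v^2}\quad(j\le0),\qquad\zeta^\star_j=1-\frac{2^{-j}}{3v^2}\quad(j\ge0).$$
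Its action is $H_0=1/(2v^2)$.

Indeed, for the unsmoothed map, reaching a point $\zeta$ between $-2$ and the corner costs $(1-\rho^2)\zeta^2/2$. Escape to the left is thus more expensive than $H_0$. Cutting a path at its last upward crossing of the corner leaves a strictly convex quadratic problem, whose solution is $\zeta^\star$. This path jumps over the corner, from about $3\rho/4$ to about $3/4$.

Choose cutoffs $\phi_0,\phi_1$ on the circle, with disjoint supports in $(-\frac14,\frac14)$, such that $\phi_0=1$ near $[0,\zeta^\star_{-2}]$ and $\phi_1=1$ near $\zeta^\star_{-1}$. Choose cutoffs $\chi_0,\chi_\pm$ with values in $[0,1]$, supported in $R,R_\pm$, and equal to $1$ on the concentric rectangles of half the size. Define
$$G_\beta=\chi_0\,(1+\kappa\beta w),\qquad G=\sum_{i=\pm1}\chi_i\,(1-\kappa iw),$$
$$f_\beta(y,\zeta)=\bigl(g(y),\ h(\zeta)+\eta\phi_0(\zeta)G(y)+\eta\phi_1(\zeta)G_\beta(y)\bigr).$$
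For small $\eta>0$, this is a diffeomorphism, and it satisfies Assumption 2.1 by structural stability.

After its last visit to a small neighbourhood of $\{\zeta=0\}$, a path of bounded action visits the smoothing and coupling regions a bounded number of times. So these modifications change its action arbitrarily little. Hence $H$ is close to $H_0$. Moreover, transition paths of action at most $H_0+c$ have small base noise, and follow $\zeta^\star$ closely until they are near $\zeta=1$. Here $c$ is small but independent of $\eta$.

For $\eta=0$, the Hessian along optimal paths is $\sum|v_{j+1}-Df\,v_j|^2$, since $h$ is affine near $\zeta^\star$. By (5.1), a bounded Jacobi field solves the linearised dynamics, so it is zero. The bound of Lemma 5.1 therefore holds for $\eta=0$. It persists for small $\eta$, and implies Assumption 2.4 by (5.1).

**Step 3: reduction to the base.** Let $n=2n_0$. By (6.5) and (6.7),
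$$1-\lambda_0=[1+o(1)]\,\mathbb E_\mu[\psi(X_n);\tau>n].$$
By (6.1) and (6.2), we need only keep paths of action at most $H_0+c$ that jump over the corner at a time $j\ge n/2$.

On these paths, the fibre recursion is affine. With $l=n-j$, it gives
$$\zeta_n=1+2^l\bigl(\eta F-1+\sigma v_l\,\mathcal N+O(\rho^{n/2})\bigr),\qquad F=G_\beta(y_0)+\sum_{k=1}^{j-1}\rho^kG(y_k).$$
Here $y_k=Y_{j-1-k}$, the standard Gaussian variable $\mathcal N$ is independent of the base, and $v_l^2=v^2-4^{-l}/3+O(\rho^n)$.

Conversely, consider paths of this affine recursion that end in $\operatorname{supp}\psi$, below $B$, with action at most $H_0+c$. They follow the same pattern. So we may compute with the affine recursion without any restriction.

The relevant values of $\zeta_n-1$ lie in $[1.5,6]$. Given the base, the term with index $l$ is therefore bounded above and below by expressions of the form
$$C'\,\sigma^{-1}2^{-l}\exp(-C''2^{-l}/\varepsilon)\,\exp\bigl(-(1-\eta F)^2/(2v^2\varepsilon)\bigr),$$
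with positive constants $C',C''$. The sum over $l\le n/2$ of $\sigma^{-1}2^{-l}\exp(-C''2^{-l}/\varepsilon)$ is comparable to $\sigma$.

It thus suffices to find $H_\beta$ such that, uniformly in $j$,
$$\Upsilon:=e^{H_\beta/\varepsilon}\,\mathbb E\Bigl[\exp\Bigl(-\frac{(1-\eta F)^2}{2v^2\varepsilon}\Bigr)\Bigr]\quad\text{satisfies}\quad c\le\Upsilon\prod_{k=1}^m\ell_{i_k^\star}\le m^C.\tag{8.10}$$
Theorem 3.1 then identifies $H_\beta$ with $H$, and (3.8) follows.

Put $\beta_k^\star=\sum_{r\ge1}i^\star_{k+r}2^{-r}$ and $b_k^\star=|\beta_k^\star|$. Define
$$F_\star=\frac1{1-\rho}+\kappa t\sum_{k\ge0}\rho^kb_k^\star,\qquad v_\star^2=\kappa^2\sum_{k\ge0}\rho^{2k}(b_k^\star)^2,$$
$$p=\frac{1-\eta F_\star}{v^2+\eta^2v_\star^2},\qquad H_\beta=\frac p2(1-\eta F_\star).$$
Completing the square gives
$$\Upsilon=\mathbb E\exp\Bigl\{\frac{p\eta}\varepsilon\Bigl(F-F_\star-\frac{p\eta}2v_\star^2\Bigr)-\frac{\eta^2(F-F_\star-p\eta v_\star^2)^2}{2v^2\varepsilon}\Bigr\}.\tag{8.11}$$

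**Step 4: upper bound.** Drop the negative square in (8.11), and write $y_k=g(y_{k+1})+\omega_k$. The event $y_0\notin R$ contributes an exponentially small amount, because $F\le2\rho$ there. For small $\eta$, so does the event that $|\omega_k|>\frac1{10}$ for some $k<m$.

Otherwise, let $q\le m$ be maximal such that $y_k\in R_{i_k}$ for $1\le k\le q$, for some word $(i_1,\dots,i_q)$. Put
$$\beta_0=\beta,\qquad\beta_{k+1}=2\beta_k-i_{k+1},\qquad b_k=|\beta_k|.$$
By (8.8), $w_k=2\rho w_{k+1}+ti_{k+1}+\omega_k^w$. Induction on $q$ gives
$$\beta w_0-\sum_{k=1}^q\rho^ki_kw_k=\sum_{k<q}\rho^k\beta_k(ti_{k+1}+\omega_k^w)+\rho^q\beta_qw_q.\tag{8.12}$$
We have $G\le1+2\kappa$, and $G(y_{q+1})=0$ when $q<m$. Hence
$$F\le\frac1{1-\rho}+\kappa\sum_{k<q}\rho^k\beta_k(ti_{k+1}+\omega_k^w)+\kappa\rho^q(2b_q+1)-\rho^{q+1}\mathbf 1_{q<m}.$$

The word forces $\vartheta(y_q)$ into an interval of length $4\prod_{k\le q}\ell_{i_k}^{-1}$. This interval depends only on the $\vartheta$-components of $\omega_0,\dots,\omega_{q-1}$. Use (8.9), and integrate over the independent $w$-components. The word contributes at most $Ce^{p\eta\mathcal D/\varepsilon}\prod_{k\le q}\ell_{i_k}^{-1}$, where
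$$\mathcal D=\kappa t\Bigl[\sum_{k<q}\rho^k\beta_ki_{k+1}-\sum_{k\ge0}\rho^kb_k^\star\Bigr]+\frac{p\eta}2\Bigl[\kappa^2\sum_{k<q}\rho^{2k}b_k^2-v_\star^2\Bigr]+\kappa\rho^q(2b_q+1)-\rho^{q+1}\mathbf 1_{q<m}.$$

Call $k<q$ *wrong* if $\beta_ki_{k+1}<0$. Put
$$\Sigma_1=\sum_{k\text{ wrong}}\rho^kb_k,\qquad\Sigma_2=\sum_{k\le q}\rho^k|b_k-b_k^\star|.$$
If $k$ is wrong, then $b_{k+1}=2b_k+1$. Otherwise $b_{k+1}=|2b_k-1|$, which is also the recursion satisfied by $b_k^\star$. Therefore
$$|b_{k+1}-b_{k+1}^\star|\le2|b_k-b_k^\star|+4b_k\mathbf 1_{k\text{ wrong}},\qquad\Sigma_2\le\frac{4\rho}{1-2\rho}\Sigma_1\le\frac t3\Sigma_1.$$
Using $b_k^\star\le1$ and $\rho^k(b_k+1)\le2$, we obtain
$$\mathcal D\le-2\kappa t\Sigma_1+3\kappa\Sigma_2+3\kappa\rho^q-\rho^{q+1}\mathbf 1_{q<m}\le-\kappa t\Sigma_1+\rho^{q+1}\bigl(\tfrac12-\mathbf 1_{q<m}\bigr).$$

Let $k$ be the length of the common prefix of the word and $(i^\star_1,i_2^\star,\dots)$. If $k<q$, then $k$ is wrong and $\Sigma_1\ge\rho^kb_k^\star$. If $k=q<m$, then $\mathcal D\le-\rho^{k+1}/2$. Since $\rho^m\asymp\varepsilon$, condition (3.7) gives in all cases
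$$\mathcal D/\varepsilon\le C-c\,\rho^{k-m}m^{-2}.$$
At most $2^{m-k+1}$ words have a given $k$. With $r=m-k$, we conclude that
$$\Upsilon\prod_{k=1}^m\ell_{i_k^\star}\le C\sum_{r\ge0}(2\ell_+)^r\exp(-c\rho^{-r}m^{-2})\le m^C.$$

**Step 5: lower bound.** Restrict (8.11) to the event on which:

- both components of $\omega_k$ are at most $\frac1{10}$ in absolute value, for all $k<m$;
- $|w(y_m)|\le1$;
- $\vartheta(y_m)$ lies in the interval that the noisy affine recursion along $(i_m^\star,\dots,i_1^\star)$ maps onto $[-1,1]$.

This interval has length $2\prod_{k\le m}\ell_{i^\star_k}^{-1}$. By (8.8), on this event $y_0,\dots,y_m$ lie where the corresponding cutoffs equal $1$. So (8.12) gives
$$F=F_\star+\kappa\sum_{k<m}\rho^k\beta_k^\star\,\omega_k^w+O(\varepsilon).$$

Up to a bounded factor, the linear term in (8.11) is then the density of a Gaussian shift of $\omega_k^w$ by $p\eta\kappa\rho^k\beta_k^\star$. Under the shifted law, the constraints on the noise hold with probability tending to $1$. Moreover $|F-F_\star-p\eta v_\star^2|\le C\sigma$ with probability at least $1/2$. Together with (8.9), this gives the lower bound in (8.10), and (3.8) is proved.

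**Step 6: consequences.** Consider the parameters whose digits eventually repeat the block $(+,+,-)$, and those whose digits eventually repeat $(+,-,-)$. Both sets are dense, and their elements satisfy (3.7). By (3.8), the ratio $\log\Gamma/\log\sigma$ tends on them to
$$1+\frac{2(2\log\ell_++\log\ell_-)}{3\log(1/\rho)}\qquad\text{and}\qquad1+\frac{2(\log\ell_++2\log\ell_-)}{3\log(1/\rho)},$$
respectively. These two numbers are different.

For fixed $\sigma$, the ratio is continuous in $\beta$, because $\lambda_0$ and $H$ are. Hence the set of $\beta$ for which both numbers are accumulation points as $\sigma\to0$ is a dense $G_\delta$. This proves the first assertion.

Under normalised Lebesgue measure, the digits are independent fair signs. Condition (3.7) holds almost surely, by the Borel–Cantelli lemma. By the law of the iterated logarithm, the sum in (3.8) deviates from its mean by more than $\sqrt m$ infinitely often, in both directions. This proves the second assertion. ∎

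## Appendix A: Transition densities

We prove Proposition 2.3.

In the first case, $J(x,y)=\frac12\operatorname{dist}(y,f(x))^2$ and $a=1$. Let $\mathcal R$ be the set where a unique lift realises this distance. Properties (a)–(c) are immediate. At a minimiser $y$ as in (d), any two minimising lifts satisfy $y-f(x)=Df(y)^\top(z-f(y))$. Each lift determines the other, so both are unique.

In the second case, the expansion is classical [2, 15], and we recall the argument in the form needed here. Let $J(t,x;t',y)$ be the least Freidlin–Wentzell action between two space-time points. Call the pair *regular* if the minimiser is unique and its endpoints are not conjugate.

By the classical calculus of variations, regular pairs form an open set. On it, $J$ is smooth and its mixed Hessian is invertible. Its two gradients are, up to sign, the momenta at the ends. A momentum that vanishes once vanishes identically. Finally, proper subarcs of minimisers are regular. Taking for $\mathcal R$ the regular pairs with $(t,t')=(0,1)$ gives (c) and (d).

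Fix a regular pair, with minimiser $\varphi$. In a tube around $\varphi$, the function $\phi(r,z)=J(r,z;t',y)$ solves the Hamilton–Jacobi equation. Rescaling time shows that $(t'-r)\phi$ is smooth up to $r=t'$.

Solving the transport equation along minimisers gives a positive function $\alpha$, smooth up to $r=t'$, such that
$$q=(2\pi\varepsilon(t'-r))^{-d/2}\alpha\,e^{-\phi/\varepsilon}$$
satisfies $(\partial_r+\mathcal L)q=O(\varepsilon)q$, and tends to $\delta_y$ as $r\to t'$. Here $\mathcal L$ is the generator of the diffusion.

Multiply $q$ by a cutoff equal to $1$ on a smaller tube, and apply Itô's formula. The terms involving derivatives of the cutoff are supported where
$$J(t,x;r,z)+\phi(r,z)\ge J(t,x;t',y)+c.$$
By the large-deviation upper bound [11], they are exponentially smaller than $q(t,x)$. Hence the transition density equals $q(t,x)[1+O(\varepsilon)]$, locally uniformly on regular pairs. This is (b).

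For (a), let $R=\max J+2$. Divide $[0,1]$ into finitely many intervals, so short that all pairs of cost at most $R$ over one interval are regular. For these pairs, the density is at most $C\varepsilon^{-d/2}e^{-J/\varepsilon}$.

For the other pairs, it is at most $e^{-(R-1)/\varepsilon}$. To see this, use the large-deviation upper bound up to time $t'-\varepsilon$. For the remaining time, use the standard Gaussian bound $C\varepsilon^{-d}\exp(-c\operatorname{dist}(z,y)^2/\varepsilon^2)$, obtained by rescaling space and time by $\varepsilon$. The Chapman–Kolmogorov equation now gives (a). ∎
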